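\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=3.2cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cb}{\overline{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The non-escape locus of McMullen maps]{The non-escape locus of McMullen maps is locally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry the Yoccoz puzzle made of cut rays over to the parameter plane of the McMullen maps $z^n+\lambda/z^d$ with $n,d\geq3$. We prove that the set of parameters for which the free critical orbits are bounded is locally connected. This is the analogue of the MLC conjecture for these families, and the proof needs no hypothesis on the Mandelbrot set. In particular, the diameters of the Sierpi\'nski holes tend to zero. We also reduce the density of hyperbolicity in these families to the case of quadratic polynomials.
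\end{abstract}

\maketitle

\section{Introduction}

The best known problem about a parameter plane is the MLC conjecture, which asserts that the Mandelbrot set $\mathbf M$ is locally connected. Yoccoz proved local connectivity at every parameter that is not infinitely renormalizable, by transferring his puzzle from the dynamical plane to the parameter plane \cite{H}, \cite{R1}. The same problem arises in any family with a single free critical orbit. Outside the polynomials, one of the most studied examples is the family of McMullen maps
$$f_\lambda(z)=z^n+\lambda/z^d,\qquad \lambda\in\C^*,\quad n,d\geq3 .$$
Its \emph{non-escape locus} $\mathcal M_{n,d}$ is the set of $\lambda$ for which the critical points other than $0$ and $\infty$ have bounded orbits. The complement of $\mathcal M_{n,d}$ consists of the Cantor locus around $\infty$, the McMullen domain around $0$, and infinitely many Sierpi\'nski holes \cite{DLU}. We call all of these \emph{escape components}.

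Steinmetz \cite{St} and Roesch \cite{R2} studied the uniformization of the escape components. For $n=d$, Devaney \cite{D} found invariant curves that cross the Julia set in Cantor sets. Qiu, Wang and Yin \cite{QWY} built a Yoccoz puzzle from these `cut rays' and proved that the boundary of the immediate basin of $\infty$ is a Jordan curve whenever it is connected. Still for $n=d$, Qiu, Roesch, Wang and Yin \cite{QRWY} then showed that each hyperbolic component is bounded by a Jordan curve. That theorem treats one component at a time, and it does not prevent a sequence of holes from converging to a continuum. To our knowledge, the local connectivity of $\mathcal M_{n,d}$ has remained open for every pair of exponents. We prove:

\begin{thm}\label{A}
For all $n,d\geq3$, the non-escape locus $\mathcal M_{n,d}$ is a locally connected continuum. In particular, it is arcwise connected.
\end{thm}

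By a criterion of Whyburn, this amounts to the following statement.

\begin{thm}\label{B}
For all $n,d\geq3$, every escape component has a locally connected boundary. For every $\varepsilon>0$, only finitely many escape components have spherical diameter greater than $\varepsilon$.
\end{thm}

Theorem \ref{A} holds at the infinitely renormalizable parameters too, although $\mathcal M_{n,d}$ contains copies of $\mathbf M$. It says nothing about $\mathbf M$ itself, because two nearby points of a copy may be joined outside that copy. It is a parameter version of a phenomenon found by Roesch \cite{R3}: a rational Julia set can be locally connected even if a quadratic Julia set inside it is not.

Our puzzle also gives:

\begin{thm}\label{C}
If hyperbolic maps are dense among quadratic polynomials, then they are dense in the family $f_\lambda$ for all $n,d\geq3$.
\end{thm}

The main tool is the puzzle of \cite{QWY}. We construct it for unequal exponents, in a form that persists across the real parameters. A cut ray meets the basin of $\infty$ only along rays of rational angle. Hence a parameter ray of irrational angle never crosses a parameter cut ray, and any limit of such rays is confined to a single nest of parapuzzle pieces. For non-renormalizable nests we use the tableaux of Branner, Hubbard and Yoccoz, and we pass to parameters by holomorphic motions as in \cite{R1} and \cite{L}. For renormalizable nests we show that the straightening map sends the parameter rays close to dyadic rays of $\mathbf M$. These are controlled by a theorem of Petersen and Roesch \cite{PR}.

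The exponent $2$ is excluded because it leaves too few inverse branches for our cut rays to persist across the real axis.

The paper is arranged as follows.

Section 2 normalizes the family and reduces Theorem \ref{B} to a statement about parameter rays.

Section 3 constructs the cut rays.

Section 4 introduces the puzzles and parapuzzles.

Sections 5 and 6 treat the non-renormalizable and the renormalizable parameters.

Section 7 completes the proofs of the three theorems.

\section{Preliminaries and Notations}

\subsection{The quotient family}
Fix $n,d\geq3$ and put $N=n+d$. The substitution $w=nz^N/(d\lambda)$ semiconjugates $f_\lambda$ to
$$g(w)=g_v(w)=v\Big(\frac{dw+n}{N}\Big)^Nw^{-d},\qquad v=\Big(\frac nd\Big)^{d+1}\Big(\frac Nn\Big)^N\lambda^{n-1}.$$
The critical points of $g$ are $0$, $\infty$, $\zeta=-n/d$ and the simple critical point $1$. We have
$$\zeta\mapsto0\mapsto\infty\mapsto\infty,\qquad g^{-1}(0)=\{\zeta\},\qquad g(1)=v .$$
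Let $M$ be the set of $v\in\C^*$ whose orbit under $g_v$ does not tend to $\infty$. Then $\mathcal M_{n,d}$ is the preimage of $M$ under $\lambda\mapsto v$, and we work with $M$ from now on.

Large values of $v$ escape. If $v$ is small, then $|g(v)|\asymp|v|^{1-d}$, while all points with $|w|\geq C|v|^{-1/(n-1)}$ escape. So $M$ is a compact subset of $\C^*$. We fix $L$ such that $\big|\log|v|\big|<L$ on $M$.

The B\"ottcher map $b=b_v$ at $\infty$ is determined up to an $(n-1)$-th root of unity. It maps a largest domain $B_v$ conformally onto a set $\{|\xi|>r\}$. The domain $B_v$ is the whole immediate basin of $\infty$, unless that basin contains $1$. In the latter case $v\in B_v$. Rays and angles in $B_v$ are defined by $b$, and angles are measured in $\mathbb R/\mathbb Z$.

The next lemma is known; compare \cite{St}, \cite{R2}. We recall the argument in our coordinate.

\begin{lem}\label{unif}
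Let $\mathcal H$ be a component of $\Cb\setminus M$. There are integers $l\geq0$, $q\geq1$ and a conformal isomorphism $\sigma:\D\to\mathcal H$ with the following property. If $v=\sigma(\xi)$ and $\xi\neq0$, then the orbit of $v$ first enters $B_v$ at time $l$, and
$$b_v(g^l(v))^{1-n}=\xi^q .$$
\end{lem}

\begin{proof}
The maps in $\mathcal H$ are hyperbolic, so $l$ is constant. The function $\Phi(v)=b_v(g^l(v))^{1-n}$ is holomorphic with values in $\D$. It vanishes at $v=0$ or $v=\infty$ if that point belongs to $\mathcal H$. It is proper, because a bound $|\Phi|\leq r<1$ gives a bound on the escape time. Suppose $\Phi(v)\neq0$. The quasiconformal deformation $b\mapsto b|b|^\tau$ gives a holomorphic family $v(\tau)$ with $\Phi(v(\tau))=\Phi(v)|\Phi(v)|^\tau$, so $\Phi'(v)\neq0$. Thus $\Phi$ is branched only over $0$, and the lemma follows.
\end{proof}

The images of the radii under $\sigma$ are the \emph{parameter rays}. A parameter ray is \emph{irrational} if its angle is irrational. Along a parameter ray, each point $g^j(v)$ with $j\geq l$ has constant angle and $|b(g^j(v))|$ is monotone. Our goal is:

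\begin{pro}\label{main}
Let $X_\nu$ be compact subarcs of irrational parameter rays that converge in the Hausdorff topology to a set $X\subset M$. Then $X$ is a point.
\end{pro}

\subsection{Holomorphic motions}
We use two standard facts. A holomorphic motion over a simply connected hyperbolic domain extends to a holomorphic motion $H_t$ of $\Cb$ \cite{Sl}. If $u$ is meromorphic on that domain, then $t\mapsto H_t^{-1}(u(t))$ is constant or locally quasiregular. It is $K$-quasiregular on any open set where all $H_t$ are $K$-quasiconformal \cite{DH}, \cite{R1}, \cite{L}. In particular, it is either constant or open and discrete.

\subsection{Notations}
We write $v=e^t$ and $\beta=\im t$, and we choose $b$ to depend holomorphically on $t$. We also write $t\in M$ when $e^t\in M$. Let $D=\C\setminus[0,\infty)$, with $0<\arg w<2\pi$ on $D$. The \emph{upper} and \emph{lower} sides of the slit are $\arg w=0$ and $\arg w=2\pi$. An arc in $D$ from $0$ to $\infty$ divides $D$ into two parts. A point lies \emph{above} or \emph{below} the arc according as its part is adjacent to the upper or the lower side.

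\section{Cut Rays}

\subsection{Inverse branches}
For $w\in D$ let $z=w^{1/N}$, with $0<\arg z<2\pi/N$, and put
$$r(w)=(dz^n+nz^{-d})/N .$$
Then $g(w)=e^t\,r(w)^N$.

\begin{lem}\label{slit}
The function $r$ maps $D$ conformally onto the complement in $\C$ of the two rays $[1,\infty)$ and $e^{2\pi in/N}[1,\infty)$. The upper side of the slit corresponds to the first ray, and the lower side to the second.
\end{lem}

\begin{proof}
Each side of the slit is folded two-to-one onto the corresponding ray. So all values off the rays are taken equally often in $D$. The value $0$ is taken once, at $\zeta$. Values near a ray, on either side of it, are already taken near the slit. Hence no point of $D$ is mapped onto a ray.
\end{proof}

Put $\theta(w)=N\arg r(w)$ modulo $2\pi N$. The two rays lie at $\theta=0$ and at $\theta=2\pi n\equiv-2\pi d$. For $k\in\mathbb Z$ let
$$A_k=\big(2\pi k-\beta,\ 2\pi(k+1)-\beta\big).$$
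If $A_k$ is contained in $(0,2\pi n)$ or in $(-2\pi d,0)$, then
$$h_k(u)=r^{-1}\Big(\exp\frac{\log u+2\pi ik-t}{N}\Big)$$
is a univalent inverse branch $D\to D$ of $g$, holomorphic in $t$. Its image is $\{\theta\in A_k\}$. We have $h_k(0)=\zeta$. Moreover $h_k(\infty)=\infty$ in the first case and $h_k(\infty)=0$ in the second.

Since $n,d\geq3$, the branches $h_1$ and $h_{-2}$ exist for $|\beta|<2\pi$. The closures of their images lie in $D\cup\{0,\infty\}$ and meet only at $\zeta$. In addition, $h_2$ and $h_{-1}$ exist for $0<\beta<2\pi$, while $h_0$ and $h_{-3}$ exist for $-2\pi<\beta<0$.

\subsection{The cut ray}
The following construction adapts that of \cite{D} and \cite[Section 3]{QWY}.

\begin{pro}\label{cut}
For $|\beta|<2\pi$ there is an arc $\gamma_t\subset D\cup\{0,\infty\}$ from $0$ to $\infty$ such that:

1. $\gamma_t=h_1(\gamma_t)\cup h_{-2}(\gamma_t)$, and hence $g(\gamma_t)=\gamma_t$.

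2. The non-escaping points of $\gamma_t$ form a Cantor set.

3. $\gamma_t\cap B_v$ consists of $\infty$ and one ray of rational angle.

4. $\gamma_t$ moves holomorphically with $t$, and the motion commutes with $g$.
\end{pro}

\begin{proof}
Write $\varphi=h_1$ and $\psi=h_{-2}$. From $\ov{\varphi(D)}\cup\ov{\psi(D)}$ remove two small open disks around $0$ and $\infty$ whose union is forward invariant. This leaves a compact set $Y\subset D$ that both $\varphi$ and $\psi$ map into itself. By the Schwarz lemma they contract $Y$ uniformly in the hyperbolic distance of $D$. Let $x$ be the fixed point of $\varphi$.

Near $\infty$ the set $\varphi(D)$ lies in a closed sector of $D$. In the coordinate $\log b$, the map $\varphi$ has the form $s\mapsto(s+2\pi ik)/n$. So $D$ contains the tail of a ray with angle in $\frac1{n-1}\mathbb Z$, and this tail is contained in its image under $\varphi$. Its successive images, together with $\infty$ and $x$, form an arc $R$. The arc $R'=\psi(R)$ joins $0$ to $x'=\psi(x)$ and is disjoint from $R$. The arc $S=\psi(R')\cup\varphi(R')$ joins $\psi(x')$ to $\varphi(x')$ through $\zeta$. We may assume $S\subset Y$.

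Let $E$ be the closure of the union of $S$ and its images under all compositions of $\varphi$ and $\psi$. Then $E=\psi(E)\cup S\cup\varphi(E)$. It consists of these copies of $S$ and the Cantor limit set of $\{\varphi,\psi\}$. Send the gaps of the middle-third set to the copies of $S$ in their natural order. By contraction, this gives a continuous parametrization of $E$ from $x'$ to $x$.

Interior points of $S$ are mapped by $g$ into $R'$ and then escape along $R$. So the interiors of the copies of $S$ are disjoint from one another, from $R\cup R'$ and from the limit set. Therefore $\gamma_t=R'\cup E\cup R$ is an arc satisfying 1 and 2.

The arc $R'$ misses $B_v$, because a lift of a tail of $R$ that starts in $B_v$ ends at $\infty$ and not at $0$. Every escaping point of $\gamma_t\setminus R$ passes through $R'$, and $B_v$ is forward invariant. This proves 3.

Each point of $\gamma_t$ is either a point of the limit set with a given address, or the image under a given composition of a point with a given B\"ottcher coordinate. Such points depend holomorphically on $t$ and remain distinct. This proves 4.
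\end{proof}

By 1 and 3, \emph{on an irrational parameter ray the orbit of $v$ never meets $\gamma_t$}.

\begin{lem}\label{touch}
For $m\geq0$, the set of $t\in M$ with $|\beta|<2\pi$ and $g^m(v)\in\gamma_t$ contains no non-degenerate continuum. It is disjoint from the interior of $M$.
\end{lem}

\begin{proof}
Extend the motion of $\gamma_t$ to a motion $H_t$ of the sphere, and put $\Phi(t)=H_t^{-1}(g^m(v))$. The set in question is the preimage under $\Phi$ of the Cantor set of Proposition \ref{cut}. Suppose it is not empty. Then $\Phi$ is not constant, since some parameters escape. So $\Phi$ is discrete, which gives the first claim. It is also open, and escaping points are dense in $\gamma_t$, which gives the second.
\end{proof}

\subsection{The position of the critical value}
Define arcs in $g^{-1}(\gamma_t)$ from $0$ to $\infty$ by
$$\ell_t=\begin{cases}h_1(\gamma_t)\cup h_{-1}(\gamma_t),&0<\beta<2\pi,\\
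h_1(\gamma_t)\cup h_{-3}(\gamma_t),&-2\pi<\beta<0 .\end{cases}$$
Consider the rectangles
$$\QQ_1=\{|\re t|<L,\ |\beta|<2\pi\},\qquad \QQ_2=\{|\re t|<L,\ 0<\beta<2\pi\}.$$

\begin{defi}
A parameter $t\in\QQ_1$ is of type $1$ if $\beta=0$, or $\beta>0$ and $v$ lies above $\ell_t$, or $\beta<0$ and $v$ lies below $\ell_t$. A parameter $t\in\QQ_2$ is of type $2$ if $v$ lies below $\ell_t$ and above $\ell_{t-2\pi i}$. The graph attached to these types is, respectively,
$$\Gamma=\gamma_t\quad(t\in\QQ_1),\qquad\qquad\Gamma=\gamma_t\cup\gamma_{t-2\pi i}\quad(t\in\QQ_2).$$
\end{defi}

In the second case the two arcs meet only at $0$, $\zeta$ and $\infty$. We call $h_k(D)$ a \emph{tile} of $\Gamma$ if $k\in\{1,-2\}$ in type 1, or $k\in\{1,2,-1,-2\}$ in type 2. The tiles cover $\Gamma\setminus\{0,\zeta,\infty\}$.

\begin{lem}\label{types}
1. Let $v\in M$, and suppose $g(v)\notin\gamma_t$ for each logarithm $t$ of $v$ with $|\beta|<2\pi$. Then $v$ has a logarithm of type $1$ or $2$.

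2. The parameters of type $i$ form an open set that stays away from the horizontal sides of $\QQ_i$. At its boundary points in $\QQ_i$ we have $g(v)\in\Gamma$.
\end{lem}

\begin{proof}
Part 1 follows from the definition.

If $|\beta|$ is small, then $g$ maps a neighborhood of $[e^{-L},e^L]$ close to a compact part of the positive axis, and hence off $\gamma_t$. So $\ell_t$ avoids this neighborhood, and $t$ is of type 1. Applied to $t$ and to $t-2\pi i$, this also shows that type 2 does not occur near the horizontal sides of $\QQ_2$.

For $\beta>0$ the arc $\ell_t$ lies in $\{|\theta|\leq4\pi\}$. The rest of $D$ is connected and contains all points close to the lower side of $[e^{-L},e^L]$. So $v$ lies below $\ell_t$ when $\beta$ is near $2\pi$. For $\beta<0$ the arc $\ell_t$ avoids $\{|\theta|<2\pi\}$, so $v$ lies above $\ell_t$ when $\beta$ is near $-2\pi$. Thus type 1 does not occur near the horizontal sides of $\QQ_1$.

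Finally, away from $\beta=0$ the type can change only when $v$ lies on one of the arcs in its definition. These arcs are contained in $g^{-1}(\Gamma)$.
\end{proof}

\section{Puzzles and Parapuzzles}

In Sections 4, 5 and 6 we assume the following.

\smallskip
\textbf{Hypothesis:} \emph{$t_0\in M$ is of type $i\in\{1,2\}$, $\Gamma$ is the corresponding graph over $\QQ=\QQ_i$, and $g(v)\notin\Gamma$ at $t_0$.}

\subsection{The puzzle}
Let $\Delta_\infty=\{|b|>\rho\}$ and $\Delta=g^{-2}(\Delta_\infty)$. We choose $\rho$ so large that, for $|\re t|\leq L$, we have $\ov{\Delta_\infty}\subset B_v$ and $\ov\Delta$ is a union of three disjoint closed disks around $0$, $\zeta$ and $\infty$. Then $g(\ov\Delta)\subset\Delta$.

Put $\Gamma_m=g^{-m}(\Gamma)$. A \emph{face} of depth $m$ is a component of $\Cb\setminus\Gamma_m$. A \emph{piece} of depth $m$ is a component of $\Cb\setminus g^{-m}(\Gamma\cup\ov\Delta)$. We write $P_m(w)$ for the piece of depth $m$ containing $w$, if there is one. Any two pieces are nested or disjoint.

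Since $0$ has only one preimage, the preimage of a path connected set containing $0$ is path connected. Hence faces and pieces are simply connected. For the same reason, and by induction, $\Gamma_m\setminus\{\infty\}$ is connected. Consequently,
\begin{equation}\label{corner}
\text{every face has at most one corner at }\infty .
\end{equation}
For $m\geq1$ the map $g$ sends each piece of depth $m$ properly onto a piece of depth $m-1$. The degree is two if the piece contains $1$, and one otherwise. The same holds for faces.

Suppose $m\geq1$ and $g^{m-1}(v)\notin\Gamma\cup\ov\Delta$. Then $g^{-m}(\ov\Delta)$ is a union of disjoint closed disks. Each of them meets $\Gamma_m$ in a star, and their centers include all branch points of $\Gamma_m$. So each face contains exactly one piece, obtained by cutting off its corners. Every edge of $\Gamma_1$ lies on a cycle, so its two sides belong to different faces. This property passes to $\Gamma_m$. The pieces of depth $m$ are therefore Jordan domains.

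The two types were chosen to give the next lemma. It plays the role of the admissible graphs of \cite{QWY}.

\begin{lem}\label{adm}
Let $t$ be of type $i$ with $g(v)\notin\Gamma\cup\ov\Delta$. Then $P_i(1)$ is disjoint from $g^{-1}(\Delta)$ and from the tiles of $\Gamma$. In particular, its closure is disjoint from $\Gamma\cup\ov\Delta$. If $i=2$, then also $g(P_2(1))\cap P_2(1)=\emptyset$.
\end{lem}

\begin{proof}
The claim about $g^{-1}(\Delta)$ is clear.

\textbf{Type 1.} The only preimage of $v$ in the critical face of depth one is the point $1$, and $1\notin D$. Let $k\in\{1,-2\}$. The set $h_k(D)\setminus\Gamma_1$ has an upper and a lower part, the images of the two parts of $D\setminus\gamma_t$. It suffices to find a preimage of $v$ in $D$ in the face containing each part.

Suppose $\beta>0$. Then $v$ lies above $\ell_t$, and hence above $\gamma_t$. So the upper part contains $h_k(v)$. The lower part is adjacent, across a preimage of the positive axis, to the upper part of $h_{k+1}(D)$. That part contains $h_{k+1}(v)$. The case $\beta<0$ is the same, with upper and lower exchanged and $h_{k-1}$ in place of $h_{k+1}$. If $\beta=0$, we use the two boundary values of $h_k$ at $v$.

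\textbf{Type 2.} The face $F$ of depth one containing $v$ lies between $\ell_t$ and $\ell_{t-2\pi i}$, so $F\subset D$. If the critical face of depth two met $h_k(D)$, it would equal $h_k(F)$. This is impossible since $1\notin D$. Finally, the piece $g(P_2(1))\subset F$ does not contain $1$, so it is disjoint from $P_2(1)$.
\end{proof}

\subsection{The parapuzzle}
Put $\PP_{-1}=\QQ$. If $g^m(v)\notin\Gamma$ at $t_0$, let $\PP_m$ be the component containing $t_0$ of
$$\{t\in\QQ;\ g^m(v)\notin\Gamma\cup\ov\Delta\}.$$
These domains are nested. By Lemma \ref{types}, all parameters in $\PP_1$ are of type $i$.

\begin{lem}\label{para}
Whenever the domains involved are defined, the following hold.

1. $\PP_m$ is simply connected. Over $\PP_{m-1}$, the set $\bigcup_{j\leq m}g^{-j}(\Gamma\cup\partial\Delta)$ moves holomorphically, compatibly with the dynamics.

2. $\PP_m$ is not contained in $M$.

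3. If $m$ is large, $s\geq m$ and $g^s(v)\in P_i(1)$ at $t_0$, then $\PP_{s+i}\Subset\PP_m$.
\end{lem}

\begin{proof}
1. The motion at depth zero comes from Proposition \ref{cut} and the B\"ottcher coordinate. Suppose the motion at depth $m$ is defined over the simply connected domain $\PP_{m-1}$, and extend it to $H_t$. Then $\PP_m$ is a component of the preimage of a bounded simply connected piece under $t\mapsto H_t^{-1}(v)$. This map omits $\infty$ and is open or constant. So $\PP_m$ is simply connected by the maximum principle. Over $\PP_m$ the value $v$ avoids the moving set, and the motion lifts to depth $m+1$.

2. Otherwise $g^m(v)\in\Gamma$ and $t\in M$ at every point of $\partial\PP_m\cap\QQ$. By Lemma \ref{touch}, this set cannot separate $\QQ$. Then $\PP_m$ is dense in $\QQ$ and $\QQ\subset M$, which is false.

3. On the vertical sides of $\QQ$ the orbit of $v$ enters $\Delta$ within a bounded time. With Lemma \ref{types}, this gives $\PP_m\Subset\QQ$ for large $m$. On $\PP_{s+i}$ we have $g^s(v)\in P_i(1)$. By Lemma \ref{adm}, this point stays outside an open neighborhood of $\Gamma\cup\ov\Delta$ that varies continuously over $\QQ$. So $g^s(v)\notin\Gamma\cup\ov\Delta$ on $\ov{\PP_{s+i}}$. By invariance the same holds for $g^m(v)$.
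\end{proof}

\begin{defi}
We call $t_0$ recurrent if the orbit of $v$ never meets $\Gamma$ and enters $P_m(1)$ for every $m$. We call it periodic if, in addition, there is $p\geq1$ such that $g^p(1)\in P_m(1)$ for every $m$.
\end{defi}

\section{Non-renormalizable Parameters}

We often use the following remark. Suppose arcs $X_\nu$ converge to a non-degenerate continuum through $t_0$. Then, along a subsequence, suitable subarcs converge to a non-degenerate continuum through $t_0$ inside any given neighborhood of $t_0$. We call this \emph{localizing}.

\subsection{The non-recurrent case}

\begin{pro}\label{nonrec}
Suppose $t_0$ is not recurrent. Let $X_\nu\subset\QQ$ be arcs on which the orbit of $v$ never meets $\Gamma$, and suppose $X_\nu\to X$ with $t_0\in X\subset M$. Then $X=\{t_0\}$.
\end{pro}

\begin{proof}
There are $m\geq1$ and $s\geq0$ such that, at $t_0$, the piece $P_m(1)$ is defined and $g^j(v)\notin\ov{P_m(1)}$ for all $j\geq s$. If the orbit meets $\Gamma$, this follows from Lemma \ref{adm} with $m=i$. Otherwise it follows from the definition. Suppose $X$ is not a point, and localize so that $X\subset\PP_{m-1}$.

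Fix $j\geq0$. For large $\nu$, the point $g^{s+j}(v)$ avoids $g^{-m}(\Gamma\cup\ov\Delta)$ along $X_\nu$. It therefore stays in one moving piece of depth $m$. This piece is not $P_m(1)$, because $X_\nu$ passes near $t_0$. After taking a diagonal subsequence, it is a piece $Q^j$ independent of large $\nu$. For $t\in\PP_{m-1}$ put
$$C_l(t)=\{w;\ g^j(w)\in Q^j(t)\text{ for }0\leq j\leq l\}.$$
Then $g^s(v)\in\ov{C_l(t)}$ for all $t\in X$ and all $l$. Each $Q^j$ is mapped conformally onto a piece containing $Q^{j+1}$. So $g^l:C_l(t)\to Q^l(t)$ has an inverse $\eta_{l,t}$ that is holomorphic in $t$.

By Lemma \ref{para}, there is $t_1\in\PP_{m-1}\setminus M$. The map at $t_1$ is hyperbolic. For a fixed large $l_0$, the sets $g^{l-l_0}(C_l(t_1))$ belong to a finite family of domains with locally connected boundaries. Their closures avoid the postcritical set, since they stay outside $\Delta$ for $l_0$ steps. Expansion gives $\diam C_l(t_1)\to0$.

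Let $H_t$ extend the motion of depth $m$. For distinct $y,y'\in Q^l(t_0)$, the functions
$$t\longmapsto\eta_{l,t}(H_t(y))-\eta_{l,t}(H_t(y'))$$
are holomorphic, uniformly bounded and nowhere zero on $\PP_{m-1}$. At $t_1$ they tend to zero as $l\to\infty$. By the theorems of Montel and Hurwitz, they do so locally uniformly. Hence $\bigcap_l\ov{C_l(t)}$ is a single point $x(t)$, which is holomorphic in $t$ and does not escape.

Since $g^s(v)=x(t)$ on $X$, this identity holds on all of $\PP_{m-1}$. That is impossible at $t_1$.
\end{proof}

\subsection{The recurrent case}
Let $t_0$ be recurrent. By Lemma \ref{adm}, every return time to $P_i(1)$ is at least $i$. After $i$ steps, $\partial P_i(1)$ lies in the invariant set $\Gamma\cup\ov\Delta$, which misses $\ov{P_i(1)}$. So every return domain is compactly contained in $P_i(1)$. Let $V$ be the first return domain containing $1$. The forward images of $\partial V$ avoid $P_i(1)$, and therefore
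\begin{equation}\label{nice}
g^j(\partial V)\cap\ov V=\emptyset\qquad(j\geq1).
\end{equation}
Let $V'\Subset V$ be the first return domain to $V$ containing $1$. Let $s_0<s_1<\cdots$ be all the times at which $g^s(v)\in V$. Let $W_k$ be the piece containing $v$ that $g^{s_k}$ maps onto $V$, and let $\delta_k$ be the degree of this map. By \eqref{nice}, $W_{k+1}\Subset W_k$. Put
$$\mathcal K=\{k;\ g^{s_k}(v)\in V'\}.$$

\begin{lem}[Branner--Hubbard, Yoccoz]\label{tab}
If $t_0$ is recurrent and not periodic, then $\sum_{k\in\mathcal K}1/\delta_k=\infty$.
\end{lem}

\begin{proof}
The first return map to $V$ has a single critical point, which is simple. Its critical tableau is recurrent and not periodic. For such a tableau, the sum of $2^{-j}$ over all descendants of a critical annulus is infinite, where $j$ is the generation of the descendant. See \cite{BH}, \cite[Section 1]{Mi}, or \cite[Sections 4.4 and 7.1]{QWY}. A descendant of $V\setminus\ov{V'}$ of generation $j$ is the annulus between the critical preimages of $W_k$ and $W_{k+1}$, for some $k\in\mathcal K$ with $2\delta_k=2^j$.
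\end{proof}

\begin{pro}\label{rec}
If $t_0$ is recurrent and not periodic, then $\bigcap_m\ov{\PP_m}=\{t_0\}$.
\end{pro}

\begin{proof}
Let $\mathcal U=\PP_m$, where $m$ is large and exceeds the depth of $V'$. Over $\mathcal U$ the curves $\partial V$ and $\partial V'$ move holomorphically, and \eqref{nice} persists. Extend this motion to $H_t$. Let $\WW_k$ be the parapuzzle piece of the same depth as $W_k$.

By Lemma \ref{para}, $\WW_k\Subset\mathcal U$ for large $k$. We consider only such $k$. The maps $H_t$ are then $K$-quasiconformal on $\WW_k$, with $K$ independent of $k$. We have $g^{s_k}(v)\in\partial V$ on $\partial\WW_k$, and $g^{s_{k+1}}(v)\in\ov V$ on $\ov{\WW_{k+1}}$. So $\WW_{k+1}\Subset\WW_k$ by \eqref{nice}.

\textbf{Step 1.} \emph{The curve $\partial W_{k+1}$ moves holomorphically over $\WW_k$.}

We lift the motion of $\partial V$ successively to the curves $g^j(\partial W_{k+1})$, with $j$ decreasing from $s_{k+1}$ to $0$. Suppose this has been done for some $j\geq1$. By \eqref{nice}, the orbit of a point on the $j$-th curve meets $\partial V$ only at time $s_{k+1}-j$. So the times at which it lies in $V$ do not depend on $t$. At $t_0$, none of these times exceeds $s_k-j$. But $g^{s_k}(v)\in V$ throughout $\WW_k$. Hence $v$ never lies on the $j$-th curve, and the motion lifts once more.

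Extend the motion of $\partial W_{k+1}$ to a motion $H^{k+1}_t$ fixing $\infty$, and put $W_{k+1}(t)=H^{k+1}_t(W_{k+1})$. By the argument principle, $g^{s_{k+1}}$ still maps $W_{k+1}(t)$ properly onto $V(t)$. Thus
$$\Phi_{k+1}(t)=(H^{k+1}_t)^{-1}(v)$$
maps $\WW_{k+1}$ properly onto $W_{k+1}$. Let $\kappa_{k+1}$ be its degree.

\textbf{Step 2.} \emph{$\kappa_{k+1}\leq\kappa_k$.}

Fix $y_0\in W_{k+1}$ and put $y(t)=H^{k+1}_t(y_0)$ for $t\in\WW_k$. The holomorphic function $v-y(t)$ has $\kappa_{k+1}$ zeros in $\WW_{k+1}$. Since $g^{s_{k+1}}(y(t))\in V(t)$, property \eqref{nice} on $\ov{\WW_k}$ keeps $y(t)$ away from $\partial W_k(t)$. So $u(t)=(H^k_t)^{-1}(y(t))$ stays in a compact subset of $W_k$.

The zeros of $v-y(t)$ are those of $\Phi_k-u$, with the same indices. Deforming $u$ to a constant inside a compact subset of $W_k$, we see that there are $\kappa_k$ of them in $\WW_k$. This proves Step 2. In particular, the degrees $\kappa_k$ have an upper bound $\kappa$.

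\textbf{Step 3.} \emph{The moduli have infinite sum.}

The map $\Psi_k(t)=H_t^{-1}(g^{s_k}(v))$ is $K$-quasiregular and proper from $\WW_k$ onto $V$. On $\partial\WW_k$ it agrees with $g_{v_0}^{s_k}\circ\Phi_k$, where $v_0=e^{t_0}$. So its degree is $\kappa_k\delta_k$. If $k\in\mathcal K$, then $\Psi_k(\WW_{k+1})\subset V'$. The extremal distance between $\WW_{k+1}$ and $\partial\WW_k$ is then at least
$$\frac{\operatorname{mod}(V\setminus\ov{V'})}{K\kappa\,\delta_k}.$$
The proposition follows from Lemma \ref{tab} and the Gr\"otzsch inequality.
\end{proof}

\section{Renormalizable Parameters}

In this section $t_0$ is periodic, with least period $p$. The parapuzzle pieces need not shrink to a point, so we estimate the parameter rays directly.

\subsection{Straightening}
Put $G=g^p$ and $U_j=P_{m+jp}(v)$, where $m$ is the depth of $W_k$ for a large $k$. Then $G:U_{j+1}\to U_j$ has degree two and critical value $v$. Each $U_j$ is one of the pieces $W_k$, so $U_{j+1}\Subset U_j$. Let $\widehat U_j$ be the face of the same depth that contains $U_j$.

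Choose a smooth disk between two consecutive pieces $U_j$, and pull it back by $G$. This gives an analytic family of quadratic-like maps over a small disk $\mathcal D$ around $t_0$. After increasing $m$, their domains contain $\ov{U_0}$. We need the following facts from Douady and Hubbard \cite[Chapters II and IV]{DH}.

\begin{itemize}
\item After shrinking $\mathcal D$, there are a continuous map $\chi:\mathcal D\to\C$ and hybrid conjugacies from $G$ to $z^2+\chi(t)$. Their compositions $T_t$ with the B\"ottcher maps of $z^2+\chi(t)$ depend continuously on $t$ on a fundamental annulus.
\item For $c\in\mathbf M$, the set $\chi^{-1}(c)$ is analytic. If $\chi$ is not constant, it is open at the points of $\chi^{-1}(\mathbf M)$.
\end{itemize}

The function $T_t$ satisfies $T_t\circ G=T_t^2$. It is defined wherever the quadratic Green function exceeds its value at the critical point. By lifting, for any fixed $J$ it is jointly continuous on $\ov{U_0}\setminus U_J$ for $t$ near $t_0$, and $|T_t|>1$ there. If $\chi(t)\notin\mathbf M$, then
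$$y(t):=T_t(v)=\phi_{\mathbf M}(\chi(t)),$$
where $\phi_{\mathbf M}:\C\setminus\mathbf M\to\C\setminus\ov\D$ is the usual uniformization.

We also use the shrinking of dyadic carrots, proved by Petersen and Roesch \cite{PR}. Dudko \cite{Du} independently proved the closely related decoration theorem. We need only the rays inside the carrots.

\begin{thm}[Petersen--Roesch]\label{carrot}
The diameter of the ray tail
$$\phi_{\mathbf M}^{-1}\big\{\exp\big(2^{-a}(s+2\pi ik)\big);\ 0<s\leq1\big\}$$
tends to zero as $a\to\infty$, uniformly in $k\in\mathbb Z$.
\end{thm}

The density of the hyperbolic metric of $\C\setminus\mathbf M$ tends to infinity at $\partial\mathbf M$. So the same conclusion holds for hyperbolic neighborhoods of fixed radius of these tails.

\subsection{Parameter rays near a small Mandelbrot set}

\begin{pro}\label{ren}
Suppose $t_0$ is periodic. Let $X_\nu$ be compact subarcs of irrational parameter rays, and suppose $X_\nu\to X$ with $t_0\in X\subset M$. Then $X=\{t_0\}$.
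\end{pro}

\begin{proof}
Choose $J\geq3$ with $(J-1)p\geq m+p+2$. Shrink $\mathcal D$ so that, over a neighborhood of $\ov{\mathcal D}$, the puzzle of depth $m+Jp$ moves holomorphically and $T_t$ is continuous on $\ov{U_0}\setminus U_J$. Suppose $X$ is not a point, and localize so that $X\subset\mathcal D$. The constants below do not depend on $\nu$.

Any given parapuzzle piece contains $X_\nu$ for large $\nu$. Hence $\chi(X)\subset\mathbf M$, whereas $\chi(X_\nu)\cap\mathbf M=\emptyset$. We will show that
\begin{equation}\label{goal}
\diam\chi(X_\nu)\to0 .
\end{equation}
Then $X$ lies in a fiber $\chi^{-1}(c)$ with $c\in\mathbf M$. This fiber is a proper analytic subset of $\mathcal D$, so it is discrete, and we have a contradiction.

For $t\in X_\nu$ put $z_j=G^j(v)$, and let $e(t)$ be the first $j$ with $z_j\notin U_1$. Let $s\leq\infty$ be the first $j$ with $z_j\notin\widehat U_1$. The number $s$ is constant on $X_\nu$, because the orbit never meets $\Gamma$. Moreover, $e(t)$ is the smaller of $s$ and the first $j$ with $g^{m+p}(z_j)\in\ov\Delta$. By Lemma \ref{unif}, $e$ is monotone along $X_\nu$. Its minimum $a_0$ tends to infinity with $\nu$.

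Put $a=a_0+J-1$. We cover $X_\nu$ by the three subarcs
$$\{e\leq a\},\qquad\{a<e<s\},\qquad\{e=s\},$$
some of which may be empty.

\textbf{Step 1.} \emph{If $k\leq e<k+J$ on a subarc, then its image under $\chi$ has bounded hyperbolic diameter in $\C\setminus\mathbf M$.}

On such a subarc, $z_k$ moves in the annulus $U_0\setminus U_J$ and avoids $\Gamma_{m+Jp}$. This graph is connected, so it contains a holomorphically moving arc that joins the two boundary curves of the annulus. Hence $z_k$ winds around the annulus by a bounded amount. By continuity of $T_t$, a continuous branch of
$$\log T_t(z_k)=\log y(t)^{2^k}$$
has bounded oscillation, and its real part lies in a fixed compact subset of $(0,\infty)$. The right half-plane covers $\C\setminus\mathbf M$, and multiplication by $2^k$ is an isometry of it. This proves Step 1.

Since $\chi(X_\nu)$ approaches $\mathbf M$, the images of the first and third subarcs have diameters tending to zero. From now on we assume that the middle subarc is not empty.

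\textbf{Step 2.} \emph{On the middle subarc, the orbit follows an invariant sector at $\infty$.}

Take $t\in X_\nu$ with $e(t)=a_0$. Since $a_0<s$, we have $g^{m+p}(z_{a_0})\in\ov\Delta$, and so $z_a\in\ov{\Delta_\infty}$. By Lemma \ref{unif}, the points $z_j$ with $j\geq a$ lie in $B_v$ for every $t\in X_\nu$.

By Proposition \ref{cut}, each graph $\Gamma_k$ meets $B_v$ in a union of rays. By \eqref{corner}, the faces $\widehat U_0$ and $\widehat U_1$ therefore meet $B_v$ in single sectors. Let $I_0\supset I_1$ be their intervals of angles. Multiplication by $n^p$ maps $I_1$ homeomorphically onto $I_0$. Iterating its inverse gives intervals $I_0\supset I_1\supset I_2\supset\cdots$. Put $\tau_j=n^{-m-2-jp}\log\rho$ and
$$\Sigma_j=\{w\in B_v;\ \text{the angle of $w$ is in }\ov{I_{j+1}},\ \ \tau_{j+1}\leq\log|b(w)|\leq\tau_j\}.$$

Let $t$ lie on the middle subarc, and write $e=e(t)$. The angles of $z_a,\dots,z_e$ belong to $I_1$, and $z_e\in U_0\setminus U_1$. Hence
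$$z_e\in\Sigma_0,\qquad z_a\in\Sigma_{e-a}.$$
For $j\leq e-a$, the set $\Sigma_j$ is a full rectangle in the B\"ottcher coordinate. Indeed, either $B_v$ is the whole immediate basin, or $v\in B_v$ and $\log|b(v)|\leq\tau_{e-a+1}$. We have $\Sigma_0\subset\ov{U_0}\setminus U_1$. For $1\leq j\leq e-a$ we have $\Sigma_j\subset\ov{U_1}$ and $G(\Sigma_j)=\Sigma_{j-1}$. The union $\Sigma=\Sigma_0\cup\dots\cup\Sigma_{e-a}$ is a simply connected staircase.

\textbf{Step 3.} \emph{The image of the middle subarc lies within a bounded hyperbolic distance of one dyadic ray tail.}

The quadratic Green function is at least $c\,2^{a-e}$ on $\Sigma$, and at most $C2^{-e}$ at $v$. Since $a$ is large, $T_t$ is defined on $\Sigma$. Let $\Lambda$ be a continuous logarithm of $T_t$ on $\Sigma$. On the connected set $\Sigma_1\cup\dots\cup\Sigma_{e-a}$, the difference $\Lambda\circ G-2\Lambda$ is a constant in $2\pi i\mathbb Z$. So exactly one choice of $\Lambda$ satisfies
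$$\Lambda\circ G=2\Lambda ,$$
and this choice is continuous in $t$.

We may assume that $\mathcal D$ was chosen so small that the rectangles $\Sigma_0$ and $\Sigma_1$ exist and move continuously over $\ov{\mathcal D}$. Then the oscillation of $\Lambda$ on $\Sigma_0\cup\Sigma_1$ is bounded. Since $\Lambda=\Lambda\circ G-\Lambda$ on $\Sigma_1$, the function $\Lambda$ itself is bounded on $\Sigma_0$. Its real part is also bounded away from zero there. Now
$$y(t)^{2^a}=\exp\Lambda(z_a),\qquad\Lambda(z_a)=2^{a-e}\Lambda(z_e).$$
Thus $\Lambda(z_a)$ stays in a fixed truncated cone $\{|\im\xi|\leq C\re\xi\leq C^2\}$. In the right half-plane, this cone lies within a bounded hyperbolic distance of $(0,1]$. By continuity, there is a single integer $k$ such that
$$y(t)=\exp\big(2^{-a}(\Lambda(z_a)+2\pi ik)\big)$$
on the whole middle subarc. This proves Step 3.

Theorem \ref{carrot} now gives \eqref{goal}.
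\end{proof}

\section{Local connectivity of the non-escape locus}

\noindent\textit{Proof of Proposition \ref{main}.}
Suppose $X$ is a non-degenerate continuum. Consider the values $v\in M$ for which $g(v)\in\gamma_t$ for some logarithm $t$ with $|\beta|<2\pi$. By Lemma \ref{touch}, they form a countable union of totally disconnected compact sets. By Baire's theorem, such a union cannot contain $X$. So Lemma \ref{types} gives a point of $X$ with a logarithm $t_0$ satisfying the Hypothesis of Section 4. Localize near this point and lift to the $t$-plane.

On $X_\nu$ the orbit of $v$ never meets $\Gamma$. There are three cases.

\textbf{Case 1: $t_0$ is not recurrent.} This contradicts Proposition \ref{nonrec}.

\textbf{Case 2: $t_0$ is recurrent and not periodic.} Fix $m$. For large $\nu$ the arc $X_\nu$ meets $\PP_m$, and $g^m(v)\notin\Gamma\cup\ov\Delta$ along it. Hence $X_\nu\subset\PP_m$ and $X\subset\ov{\PP_m}$. This contradicts Proposition \ref{rec}.

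\textbf{Case 3: $t_0$ is periodic.} This contradicts Proposition \ref{ren}.
\hfill$\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{B}.}
Let $\sigma:\D\to\mathcal H$ be as in Lemma \ref{unif}. We claim that the maps $\xi\mapsto\sigma(r\xi)$ converge uniformly on the unit circle as $r\to1$. Otherwise there are compact radial segments tending to the unit circle whose images have diameters bounded below. After small rotations their angles are irrational. A subsequence of the images converges to a non-degenerate continuum in $\partial\mathcal H\subset M$, contrary to Proposition \ref{main}. So $\sigma$ extends continuously to $\ov\D$, and $\partial\mathcal H$ is locally connected.

Suppose infinitely many components have diameter greater than $\varepsilon$. Each of them contains a compact subarc of an irrational parameter ray with diameter at least $\varepsilon/3$. The components are distinct, so any Hausdorff limit of these arcs lies in $M$. This again contradicts Proposition \ref{main}.

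The map $\lambda\mapsto v$ is a finite covering of the sphere branched only at $0$ and $\infty$, and these points lie outside $M$. So both conclusions pass from $M$ to $\mathcal M_{n,d}$.
\hfill$\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{A}.}
By Lemma \ref{unif}, the components of $\Cb\setminus M$ are disks, and $0$ and $\infty$ are the centers of two of them. Hence all components of $\Cb\setminus\mathcal M_{n,d}$ are disks, and $\mathcal M_{n,d}$ is a continuum. A continuum in the sphere is locally connected if its complementary components have locally connected boundaries and diameters tending to zero \cite[Chapter VI]{W}. Theorem \ref{B} gives exactly these conditions.
\hfill$\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{C}.}
The parameters outside $M$ are hyperbolic, so it suffices to consider an interior point of $M$. By Lemmas \ref{touch} and \ref{types}, it has a logarithm $t_0$ satisfying the Hypothesis. Moreover, there is a disk in $M$ around $t_0$ on which the orbit of $v$ never meets $\Gamma$. This disk lies in every $\PP_m$. Proposition \ref{nonrec}, applied to a constant sequence of segments, shows that $t_0$ is recurrent. Proposition \ref{rec} then shows that it is periodic.

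The quadratic-like map $G:U_1\to U_0$ persists over a parapuzzle piece, and by Lemma \ref{para} this piece contains escaping parameters. The parameters in it for which $G$ has the same hybrid class as at $t_0$ therefore form a proper analytic subset. So $\chi$ is not constant near $t_0$, and it is open at $t_0$. If hyperbolic quadratic polynomials are dense, then $z^2+\chi(t)$ is hyperbolic for some $t$ arbitrarily close to $t_0$. Since $\chi(t)\in\mathbf M$ near $t_0$, the critical point $1$ is then attracted to a cycle. The corresponding McMullen map is hyperbolic.
\hfill$\Box$

\end{document}
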